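\documentclass{amsart}

\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\me}{me}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{On the exact size of $\GL(n)$ cusp forms}
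\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a positive proportion of the $L^2$-normalized spherical Hecke--Maa{\ss} cusp forms $\phi$ for $\GL_6(\ZZ)$, ordered by Laplace eigenvalue $\lambda_\phi$, have global sup-norm
\[\|\phi\|_\infty=\lambda_\phi^{21/4+o(1)}.\]
For every $n\geq 9$, we show that a positive proportion of such forms for $\GL_n(\ZZ)$ satisfy $\|\phi\|_4=\lambda_\phi^{n(n-1)(n-5)/48+o(1)}$. The main step is an analysis of all caustics of the Jacquet--Whittaker function for an open cone of spectral parameters.
\end{abstract}

\maketitle

\section{Introduction}

The sup-norm problem asks how large an $L^2$-normalized Laplace eigenfunction $\phi$ can be in terms of its eigenvalue $\lambda_\phi$. On arithmetic manifolds one has upper bounds from amplification and lower bounds from periods, but the two rarely meet. For Hecke--Maa{\ss} cusp forms on the modular surface, for instance, the classical bounds \cite{IS,Sar} place the growth exponent between $1/12$ and $5/24$. In this paper we find situations in higher rank where the exponent can be determined.

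We consider Hecke--Maa{\ss} cusp forms $\phi$ with $\|\phi\|_2=1$ on
\[X_n=\GL_n(\ZZ)\mathrm{Z}(\RR)\bs\GL_n(\RR)/\mathrm{O}_n(\RR).\]
On a fixed compact set, $\phi$ is $O(\lambda_\phi^{n(n-1)/8})$ by \cite{Sar}, and a power saving was obtained in \cite{BM}. Brumley and Templier~\cite{BT} discovered that $\phi$ can be much larger in the cusp. Blomer, Harcos and Maga proved global upper bounds, first for $n=3$ in \cite{BHM1} and then for all $n$ in \cite{BHM2}. For tempered and well-spaced Langlands parameters $\mu$, these results read
\begin{equation}\label{known}
\lambda_\phi^{n(n-1)(n-2)/24-\eps}\ll_\eps\|\phi\|_\infty\ll_\eps\lambda_\phi^{(n^2-2)(n+1)/16+\eps}.
\end{equation}
The lower bound comes from the Jacquet--Whittaker function $\Wc_\mu$, for which \cite{BT} and the recent work of Felber and T\'oth~\cite{FT} give
\begin{equation}\label{knownW}
\|\mu\|^{n(n-1)(n-2)/12}\ll\|\Wc_\mu\|_\infty\ll_\eps\|\mu\|^{(n^3-3n^2+10n-14)/12+\eps}.
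\end{equation}
Felber and T\'oth also indicate an improvement in the quadratic term of the upper exponent in \eqref{known}, and they expect the truth in \eqref{knownW} to lie strictly between the two bounds. For $n=6$, the exponents are $5$ and $119/8$ in \eqref{known}, and $10$ and $77/6$ in \eqref{knownW}.

By a \emph{cone} we mean a non-empty open subset of $\{\mu\in(i\RR)^n:\ \sum\mu_j=0\}$ that is stable under positive dilations. By the Weyl law \cite[Thm.~1.1]{MT}, the forms with Langlands parameter in a given cone make up a positive proportion of all forms, ordered by $\lambda_\phi$. The words ``almost all'' allow an exceptional set of density zero. Our results are as follows.

\begin{theorem}\label{thm1} Let $n=6$. There is a cone $\Cc$ such that, for any $\eps>0$, almost all Hecke--Maa{\ss} cusp forms $\phi$ on $X_6$ with Langlands parameter in $\Cc$ satisfy
\[\lambda_\phi^{21/4-\eps}\leq\|\phi\|_\infty\leq\lambda_\phi^{21/4+\eps}.\]
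\end{theorem}

\begin{theorem}\label{thm2} Let $n\geq 9$. There is a cone $\Cc$ such that, for any $\eps>0$, almost all Hecke--Maa{\ss} cusp forms $\phi$ on $X_n$ with Langlands parameter in $\Cc$ satisfy
\[\lambda_\phi^{n(n-1)(n-5)/48-\eps}\leq\|\phi\|_4\leq\lambda_\phi^{n(n-1)(n-5)/48+\eps}.\]
\end{theorem}

\begin{theorem}\label{thm3} Let $n=6$. For every large $\mu$ in the cone of Theorem~\ref{thm1}, and for any $\eps>0$, we have
\[\|\mu\|^{21/2}\ll\|\Wc_\mu\|_\infty\ll_\eps\|\mu\|^{21/2+\eps}.\]
\end{theorem}

\begin{remarks}
The theorems are unconditional. They fall short of a complete answer in two respects. First, the cone comes from a compactness argument, so we obtain an unspecified positive proportion of forms, although we expect the same exponents for almost all forms. Second, we expect the typical sup-norm to be $\lambda_\phi^{((n-1)^3+1)/24+o(1)}$ for every even $n\geq 6$, but we can prove the corresponding upper bound only for $n=6$.
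\end{remarks}

As explained in \cite{BT}, the function $\Wc_\mu$ is a Lagrangian state of the Toda lattice, and its peaks are governed by the caustics of an isospectral manifold of Jacobi matrices. In \cite{BT} these caustics are found by direct computation for $n=3$ and self-dual $\mu$. Our main new idea is to send one Langlands parameter to infinity. In this limit every singularity for $\GL_n$ tends to a singularity for $\GL_{n-1}$, with at most one Airy variable added. Iterating, we attach a binary forest to each singularity, and we read off the required properties from the forest.

To pass to cusp forms, we follow the strategy of \cite{BHM1} and combine the pre-trace formula with the Fourier--Whittaker expansion. After discarding a sparse set of forms, the former covers so much of $X_n$ that on the remainder the latter involves only a sum over $\SL_2(\ZZ)$.

\section{The Jacquet--Whittaker function and the Toda lattice}

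\subsection{Notation}
We put
\[r:=n-1,\qquad N:=\frac{n(n-1)}{2},\qquad H:=\frac{n(n^2-1)}{6},\qquad d:=N+r=\dim X_n.\]
We write $z=xy$ with $x\in\U_n(\RR)$ upper-triangular unipotent and $y=\diag(y_1\cdots y_r,\dots,y_1,1)$. The invariant measure is $\delta(y)^{-1}\,dx\,d^\times y$, where $\delta(y):=\prod y_j^{j(n-j)}$. The Siegel set is given by $|x_{ij}|\leq 1/2$ and $y_j\geq\sqrt{3}/2$.

We write $\mu=-iT\nu$, where $T$ is large and $\nu$ lies in a small ball $\Omega$ of the hyperplane $\sum\nu_j=0$ in $\RR^n$. The center $\nu^*$ of $\Omega$ has distinct entries and will be chosen in Section~\ref{sec3}. We take $\Cc$ to be generated by $-i$ times the concentric ball of half the radius. Then $\Cc$ is covered by the sets $-iT\Omega$ with $T$ in a geometric progression, so it suffices to study the set $\Fc(T)$ of Hecke--Maa{\ss} cusp forms with parameter in $-iT\Omega$. We have $\#\Fc(T)\asymp T^d$ by \cite[Thm.~1.1]{MT}, and $\lambda_\phi\asymp T^2$ on $\Fc(T)$. Implied constants may depend on $n$, $\Omega$, $\eps$ and an arbitrarily large exponent $A$.

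Let $\Wc_\mu$ be the standard Jacquet integral, normalized as in \cite[Section~2]{BHM2}. We define $K=K_{T,\nu}$ by
\begin{equation}\label{Kdef}
\Wc_\mu(y)=T^{-N/2}\delta(y)^{1/2}K(b),\qquad b_j=b_j(y):=(2\pi y_j/T)^2.
\end{equation}
Stade's formula \cite{Sta} (see \cite[Section~2.3]{BHM2}) and Stirling's approximation give
\begin{equation}\label{stade}
\int_{\RR_{>0}^r}|K(b)|^2\prod_{j=1}^r b_j^{s(n-j)/2}\,d^\times b\asymp_s 1,\qquad s>0.
\end{equation}
For $q\in\RR^n$, let $b[q]:=(b_je^{q_j-q_{j+1}})_{1\leq j\leq r}$, and let $\Nc(b)$ be the $L^2$-norm of $q\mapsto K(b[q])$ on the unit ball. By \eqref{stade},
\begin{equation}\label{Nbound}
\Nc(b)\ll\prod_{j=1}^r b_j^{-\eps(n-j)}.
\end{equation}

Let $L(p,b)$ be the symmetric tridiagonal matrix with diagonal $p\in\RR^n$ and off-diagonal entries $\sqrt{b_j}$. The coefficients of $\det(X-L(p,b[q]))$ are the commuting Hamiltonians of the Toda lattice. Put $h:=2/T$. Replacing $p_j$ by $-ih\,\partial/\partial q_j$ turns these coefficients into formally self-adjoint operators, and $K(b[q])$ is a joint eigenfunction whose eigenvalues are the coefficients of $\prod(X-\nu_j)$; see \cite{Ko,Gi}. In particular, it is annihilated by $-h^2\Delta+2\sum b_j[q]-|\nu|^2$. Once $|b|$ exceeds a suitable constant $C$, this operator is semiclassically elliptic with parameter $h|b|^{-1/2}$, whence
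\begin{equation}\label{decay}
K(b)\ll (T|b|)^{-A}\Nc(b),\qquad |b|\geq C.
\end{equation}
Combining this with \eqref{stade} for $s=1$ and $s=1/2$, we find a fixed compact set $\mathcal{D}\subset\RR_{>0}^r$ such that
\begin{equation}\label{mass}
\int_{\mathcal{D}}|K(b)|^2\,d^\times b\asymp 1.
\end{equation}

\subsection{States and their singularities}
A \emph{state} is a pair $w=(p^0,b^0)\in\RR^n\times\RR_{\geq 0}^r$ such that $L(p^0,b^0)$ has simple spectrum. We allow $b_j^0=0$, so that the states with a given spectrum form a compact set. Let $\Lambda_w$ be the germ at $(0,p^0)$ of
\[\{(q,p):\ L(p,b^0[q])\text{ has the same spectrum as }L(p^0,b^0)\}.\]
This is a smooth Lagrangian, because the eigenvalues of each irreducible block have independent differentials \cite{Mo}.

A \emph{generating family} of $w$ is a real analytic germ $\Phi(x,q)$ such that $\partial_x\Phi$ is a submersion and $\Lambda_w=\{(q,\partial_q\Phi):\ \partial_x\Phi=0\}$. It is unique up to fiberwise changes of $x$, additive constants, and the addition of non-degenerate quadratic forms in new variables \cite[\S19]{AGV1}. We call $\Phi(\cdot,0)$ the \emph{singularity} of $w$. Its Jacobian algebra is the local ring of $\Lambda_w\cap\{q=0\}$, and its corank is the dimension of the space of tangent vectors to $\Lambda_w$ with $dq=0$. Its Milnor number is at most $n!$, since the leading terms of the Hamiltonians are the elementary symmetric polynomials in $p$.

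For all but finitely many $\kappa\in\RR$, the functions $\xi=p-\kappa q$ are coordinates on $\Lambda_w$. We then obtain an analytic function
\begin{equation}\label{Phi}
\Phi(\xi,q;b,\nu)=\tfrac{\kappa}{2}|q|^2+q\cdot\xi-S(\xi;b,\nu)
\end{equation}
that generates $\Lambda_w$, as well as the corresponding Lagrangians for nearby $b$ and nearby spectra $\nu$.

We use the semiclassical calculus as in \cite{Zw}, with operators localized to $|q|\leq 1$.

\begin{lemma}\label{lem:local}
Let $w$ be a state with spectrum $\nu^*$, and let $\chi$ be a symbol supported in a small neighborhood of $(0,p^0)$. For $b\in\RR_{>0}^r$ near $b^0$ and $\nu$ near $\nu^*$, the function $u(q):=K(b[q])$ satisfies
\begin{equation}\label{rep}
\Op_h(\chi)u(q)=h^{-n/2}\int e^{i\Phi(\xi,q;b,\nu)/h}a(\xi)\,d\xi+O(h^A\Nc(b)),
\end{equation}
where $a$ is supported in a small fixed ball and each of its derivatives is $O(\Nc(b))$. If all $b_j^0$ are positive and $\chi(0,p^0)=1$, then $|a|\gg 1$ on a fixed neighborhood of $p^0$.
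\end{lemma}

\begin{proof}
Multiply by $e^{-i\kappa|q|^2/2h}$, take the semiclassical Fourier transform, and multiply by $e^{iS/h}$. This unitary map turns $u$ into a function $v$ and the Lagrangian into the zero section. The Toda operators, with their eigenvalues subtracted, become operators $P_l$ whose principal symbols generate the ideal of the zero section. Hence, microlocally, $h\partial_{\xi_j}=\sum_lB_{jl}P_l+hR_j$ with operators $B_{jl}$, $R_j$ of order zero. It follows that for every $B$ of order zero with small microsupport, $\partial_{\xi_j}Bv=B'v$ up to a negligible error, where $B'$ is of the same kind. Iteration and Sobolev embedding give \eqref{rep}. All symbols depend smoothly on $(b,\nu)$ up to the boundary $b_j=0$, so the estimates are uniform.

For the last claim, take a sequence with $T\to\infty$ along which $b$, $\nu$ and $a$ converge and $u$ has a semiclassical defect measure. This measure is non-zero by \eqref{mass}. It is supported on the isospectral manifold and invariant under all the Toda flows \cite[Ch.~5]{Zw}. These flows act transitively \cite{Mo}, so the measure has a smooth positive density. By \eqref{rep}, its product with $|\chi|^2$ is a constant multiple of $|\lim a|^2\,d\xi$, and the claim follows.
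\end{proof}

If $\Omega$ is small enough, we can cover $\{b:\ |b|\leq C\}$ by finitely many neighborhoods on each of which, for small $q$, the function $K(b[q])$ is a finite sum of expressions \eqref{rep}. Indeed, the part of $u$ microlocalized away from the Lagrangian is negligible by ellipticity. In particular,
\begin{equation}\label{Kpoint}
K(b)\ll T^{\omega}(b_1\cdots b_r)^{-\eps}(1+|b|)^{-A}
\end{equation}
holds with the trivial exponent $\omega=n/2$.

\subsection{The minimal exponent}
For a non-zero holomorphic germ $f$ vanishing at the origin, let $\me(f)$ be its minimal exponent, that is, the negative of the largest root of the reduced Bernstein--Sato polynomial. The log canonical threshold is $\lct(f)=\min(1,\me(f))$. We need the following facts.
\begin{itemize}
\item[(M1)] We have $\me(f(x)+g(x'))=\me(f)+\me(g)$ for disjoint sets of variables \cite{Sai,MSS}. Moreover, $\me(x^2)=1/2$ and $\me(x_1x_2x_3)=1$.
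\item[(M2)] Restriction to a submanifold does not increase $\me$, and $\me$ is lower semicontinuous in analytic families. See \cite[Thm.~E]{MP}, and \cite{SY} for the theory on complex manifolds.
\item[(M3)] If $f$ is real and $\psi$ is smooth with small support, then $\int e^{i\tau f}\psi\ll\tau^{-\me(f)+\eps}$ as $\tau\to\infty$.
\end{itemize}
To see (M3), recall that the integral has an asymptotic expansion in terms $\tau^{-\gamma}(\log\tau)^j$, see \cite[Ch.~6--7]{AGV2}. The Fourier transform of the microlocal functional equation of \cite{Sai} shows that, for the least $\gamma$ occurring as $\psi$ varies, $-\gamma$ is a root of the reduced Bernstein--Sato polynomial.

For a generating family $\Phi$ with $e\geq 1$ fiber variables, we put
\[\Phi^{(4)}:=\Phi(x^{(1)},q)-\Phi(x^{(2)},q)+\Phi(x^{(3)},q)-\Phi(x^{(4)},q).\]
By (M1), the number $\me(\Phi^{(4)})-2e$ depends only on the state.

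\section{Caustics for lacunary parameters}\label{sec3}

In this section we drop the condition $\sum\nu_j=0$. It can be restored at the end by adding a scalar matrix to $L$.

\subsection{Removing a large eigenvalue}\label{sub31}
Fix $\nu'\in\RR^{n-1}$ with distinct entries. Consider a sequence of states $w=(p^0,b^0)$ with spectrum $(\nu',M)$, where $M\to\infty$. We can write $M-L(p^0,b^0)=BB^t$, where $B$ is an $n\times(n-1)$ matrix whose only non-zero entries are $B_{jj}=\sqrt{\alpha_j}$ and $B_{j+1,j}=-\sqrt{\beta_j}$. For positive $b^0$ this is the Cholesky decomposition, and the general case follows by taking a limit. The matrix $M-B^tB$ defines a state $w'$ with spectrum $\nu'$.

More generally, put
\[\tilde\alpha_j:=\alpha_je^{q_j-q_j'},\qquad\tilde\beta_j:=\beta_je^{q_j'-q_{j+1}},\qquad\tilde\alpha_n=\tilde\beta_0=0.\]
The same factorization shows that if $(q',p')\in\Lambda_{w'}$ and
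\begin{equation}\label{back}
M-p_j'=\tilde\alpha_j+\tilde\beta_j,\qquad M-p_j=\tilde\alpha_j+\tilde\beta_{j-1},
\end{equation}
then $(q,p)\in\Lambda_w$. Let $\Phi'(x',q')$ be a generating family of $w'$ as in \eqref{Phi}. Then \eqref{back} is the relation generated by
\begin{equation}\label{giv}
\Phi=\Phi'(x',q')+M\sum_{j=1}^n q_j+\sum_{j=1}^{n-1}\bigl(\tilde\beta_j-\tilde\alpha_j-Mq_j'\bigr)
\end{equation}
with fiber variables $(x',q')$. This is a real form of the recursive step in Givental's phase function \cite{Gi}.

After passing to a subsequence, $w'$ tends to a state $w'_\infty$, and $\alpha_j/M\to c_j\in[0,1]$. As the entries of $M-B^tB$ are bounded, we have
\begin{equation}\label{small}
\alpha_j+\beta_j=M+O(1),\qquad\beta_j\alpha_{j+1}=O(1).
\end{equation}
Hence $(c_j)$ has the shape $(1,\dots,1,*,0,\dots,0)$.

We call the indices of a state its \emph{sites}. A site $j$ of $w'$ has the \emph{heir} $j$ in $w$ if $c_j>1/2$, and the heir $j+1$ if $c_j<1/2$. If $c_k=1/2$ for some $k$, we say that $k$ \emph{splits} into the \emph{children} $k$ and $k+1$. Otherwise exactly one site of $w$ is not an heir, and we say that it is \emph{inserted}.

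\begin{lemma}\label{lem:limit}
After changing the base and fiber coordinates and subtracting a function of $q$, the family \eqref{giv} converges on a fixed complex neighborhood of the base point. For an insertion, the limit is
\[\Phi'_\infty(x',\theta)+\sum_j\pm x_j^2,\]
and for a split at $k$, it is
\[\Phi'_\infty(x',\theta)+\sum_{j\neq k}\pm x_j^2+ux_k+\gamma_2x_k^2+\gamma_3x_k^3,\qquad(\gamma_2,\gamma_3)\neq(0,0).\]
Here $\Phi'_\infty$ generates $w'_\infty$, and $(\theta,u)\in\RR^{n-1}\times\RR$ are the base coordinates. The convergence takes place within an analytic family with finitely many parameters.
\end{lemma}

\begin{proof}
If $c_j\neq 1/2$, then $(\tilde\beta_j-\tilde\alpha_j-(\alpha_j+\beta_j)q_j')/M$ converges, and as a function of $q_j'$ it has a uniformly non-degenerate critical point $\theta_j(q)$ with $\theta_j(0)=0$. We put $q_j'=\theta_j+M^{-1/2}x_j$. Up to a function of $q$, the $j$th summand of \eqref{giv} then tends to $x_j^2$ times a non-vanishing function of the base, which we absorb into $x_j$. In the limit,
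\[(2c_j-1)\,d\theta_j=c_j\,dq_j-(1-c_j)\,dq_{j+1}.\]
For an insertion, the $\theta_j$ and the $q$-coordinate $u$ of the inserted site are therefore coordinates on the base.

For a split at $k$, put
\[\theta_k:=\frac{q_k+q_{k+1}}{2},\qquad\rho:=\sqrt{\alpha_k\beta_k}\,e^{(q_k-q_{k+1})/2},\qquad t_0:=\frac12\log\frac{\beta_k}{\alpha_k}\to 0.\]
With $q_k'=\theta_k+t$, the $k$th summand is $2\rho\sinh(t_0+t)-Mt$ up to a function of $q$. We substitute
\[t=\sigma x_k,\qquad u:=\sigma(2\rho\cosh t_0-\alpha_k-\beta_k),\qquad\text{where}\qquad\sigma:=\min\bigl(M^{-1/3},|Mt_0|^{-1/2}\bigr).\]
Since $M\sigma\to\infty$, we have $q_k-q_{k+1}\to 0$ for bounded $u$. Taylor's formula gives the stated limit along a subsequence, with $\gamma_2=\lim M\sigma^2t_0/2$ and $\gamma_3=\lim M\sigma^3/6$. The choice of $\sigma$ ensures that these are finite and not both zero.

All the expressions are analytic in the convergent parameters $w'$, $\alpha_j/M$, $\beta_j/M$, $M^{-1/2}$, $t_0$, $\sigma$, $1/(M\sigma)$, $M\sigma^2t_0$ and $M\sigma^3$.
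\end{proof}

In particular, \eqref{giv} is a generating family of $w$ when $M$ is large, and $\Lambda_w$ is parametrized by the solutions of \eqref{back}.

\subsection{Histories}
A \emph{history} is a sequence of $n-1$ insertions and splits, starting from a single site. We introduce two ways of decorating a history.

A \emph{marking} gives certain sites the marks P and Q, as follows. The initial site and all inserted sites are unmarked, and heirs inherit marks. When an unmarked site splits, a new pair of marks P, Q is given to its children. When a marked site splits, its mark goes to one child of our choice, and the other child is unmarked.

Now suppose that the history consists of splits only, so that it forms a binary tree. Choose a final site $f$, and call $f$ and its ancestors \emph{free}. We give the initial site the \emph{label} $1$, and we allow three kinds of steps.
\begin{itemize}
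\item[(i)] The free site splits. If its label is $o$, then the free child gets the label $2o$ and the other child gets $o$. The remaining labels are unchanged.
\item[(ii)] A non-free site with label $1$ splits. Both children get the label $1$, and the remaining labels are doubled.
\item[(iii)] A non-free site with label $2$ splits. The labels are discarded, and only the free site may split afterwards.
\end{itemize}
We call $f$ \emph{admissible} if the history obeys these rules.

\begin{lemma}\label{lem:history}
For every $n\geq 1$ and $\eta>0$, there is $\nu^*\in\RR^n$ with distinct entries such that each state $w$ with spectrum $\nu^*$ can be given a history with the following properties.
\begin{itemize}
\item[(a)] We have $\me(\Phi^{(4)})\geq 2e$.
\item[(b)] If $n\leq 6$, the singularity of $w$ is stably equivalent over $\CC$ to a polynomial in $s$ variables, of degree at most $6!+1$, whose coefficients differ by less than $\eta$ from those of $x_1^3+\dots+x_s^3$. Here $s$ is at most the number of splits.
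\item[(c)] For every marking, a tangent vector to $\Lambda_w$ vanishes if it satisfies $dq_j=0$ at all sites not marked {\rm Q} and $dp_j=0$ at all sites marked {\rm P}.
\item[(d)] Let $f$ be admissible. Put $\Gamma:=\Lambda_w\cap\{q_j=0\text{ for }j\neq f\}$, $\ell_f:=q_f$, and $\ell_j:=p_j-p_j^0$ for $j\neq f$. If no step {\rm (iii)} occurs, then $\Gamma$ is a smooth curve, and the order of vanishing of $\ell_j$ on it is at most the label of $j$. In any case, the complexification of $\Gamma$ is a smooth curve or an ordinary double point.
\end{itemize}
\end{lemma}

\begin{proof}
For $n=1$, the Lagrangian is $\{p=p^0\}$ and the claims are clear. Suppose that $\nu'$ works for $n-1$. We show that $(\nu',M)$ works for all large $M$. If not, we choose a sequence of states without a suitable history, and pass to a subsequence as in Subsection~\ref{sub31}. We extend the history of $w'_\infty$ by the insertion or split found there. It suffices to verify (a)--(d) for this history when $M$ is large.

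\emph{Property} (a). For the family $ux+x^3$, the function $\Phi^{(4)}$ is the sum of a hyperbolic plane and the restriction of $x_1^3-x_2^3+x_3^3-x_4^3$ to $x_1-x_2+x_3-x_4=0$. This restriction is a product of three independent linear forms, so the minimal exponent is $2$. For a non-degenerate fiber variable it is also $2$. By (M1), the limit in Lemma~\ref{lem:limit} satisfies (a), and by (M2), so does $w$.

\emph{Property} (b). The limit singularity is stably equivalent to that of $w'_\infty$, possibly with a cube added in the case of a split. The condition is open, by finite determinacy and the Morse lemma with parameters.

\emph{Property} (c). Suppose that there are non-zero vectors with the stated properties. We normalize them by $|(dq,dq',dp')|=1$ and pass to a limit. Differentiating \eqref{back}, we get
\begin{align*}
dp_j'&=\alpha_j(dq_j'-dq_j)+\beta_j(dq_{j+1}-dq_j'),\\
dp_j&=\alpha_j(dq_j'-dq_j)+\beta_{j-1}(dq_j-dq_{j-1}').
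\end{align*}
Let $c_j>1/2$. Then $\beta_{j-1}\to 0$ by \eqref{small}. Also $\beta_j\,dq_{j+1}\to 0$, because either $\beta_j\to 0$, or $j+1$ is the inserted site and $dq_{j+1}=0$. Hence $(2c_j-1)\,dq_j'=c_j\,dq_j$ in the limit. If $j$ is marked P, then the second equation gives $M\,dq_j'\to 0$, and the first gives $dp_j'\to 0$. The case $c_j<1/2$ is symmetric.

At a split site $k$, we have $\beta_{k-1},\alpha_{k+1}\to 0$, and the first equation gives $dq_k=dq_{k+1}$ in the limit. Both limits vanish, since at most one child is marked Q. If one child is marked P, then $M\,dq_k'\to 0$. If in addition the other child is unmarked, then $dp_k'\to 0$. If neither child is marked P, then $k$ is marked Q.

In all cases, the limit of $(dq',dp')$ satisfies the conditions in (c) for $w'_\infty$, so it vanishes. Then $dq\to 0$ as well, which contradicts the normalization.

\emph{Property} (d). Let $k$ be the split site. For $j\neq k$, with heir $j^+$, the first equation in \eqref{back} divided by $M$ tends to an equation equivalent to $q_j'=q_{j^+}$. Moreover, $p_{j^+}-p_j'\to 0$ by \eqref{small}. We write $\Gamma'$ and $\ell_j'$ for the objects attached to $w'_\infty$.

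Suppose that $k$ is free, say with free child $k$. Then $q_{k+1}=0$, and the $k$th equation tends to $e^{q_k-q_k'}+e^{q_k'}=2$. The limit curve is therefore isomorphic to $\Gamma'$, and on it
\[q_k=-q_k'^2+O(q_k'^3),\qquad\lim\ell_{k+1}/M=(1-e^{q_k'})/2.\]
This agrees with rule (i).

Suppose that $k$ is not free. Then $q_k=q_{k+1}=0$, and the $k$th equation reads
\[\ell_k'=-2\rho\bigl(\cosh(t_0+q_k')-\cosh t_0\bigr).\]
We put $q_k'=\tau x$ with $\tau:=\min(M^{-1/2},|Mt_0|^{-1})$, so that $\tau\to 0$ and $M\tau\to\infty$. Along a subsequence, the limit curve is
\[\{\ell_k'=a_1x+a_2x^2\}\subset\Gamma'\times\CC,\qquad(a_1,a_2)\neq(0,0),\]
and $\ell_k/(M\tau)$, $\ell_{k+1}/(M\tau)$ tend to $x/2$, $-x/2$. If $\ell_k'$ has order $1$, then this curve is smooth with coordinate $x$, and it has degree at most $2$ over $\Gamma'$. This agrees with rule (ii). If $\ell_k'$ has order $2$, then the curve is smooth or an ordinary double point. All the assertions in (d) persist under small perturbations of the equations and functions, so the proof is complete.
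\end{proof}

\subsection{The singularities for $n=6$}
The \emph{reduced singularity} of a state of corank $k$ is the germ in $k$ variables that remains after splitting off the non-degenerate quadratic part.

\begin{lemma}\label{lem:six}
Let $n=6$, and let $\nu^*$ be as in Lemma~\ref{lem:history} with $\eta$ sufficiently small. For every state with spectrum $\nu^*$, the corank $k$ and the reduced singularity $F$ satisfy one of the following:
\begin{itemize}
\item $k\leq 1$;
\item $k=2$ and $\lct(F)\geq 1/2$;
\item $k=3$ and the cubic part of $F$ is non-singular.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Corank at least $3$.} By (c), the corank is at most the number of pairs of marks in any marking. Call a split \emph{terminal} if no descendant of the split site splits again. There are at most three terminal splits, as they account for disjoint pairs of final sites. Whenever a pair is created at a non-terminal split, we can steer one of its marks to a terminal split. In this way each pair is assigned a terminal split of its own. Hence $k=3$, there are three terminal splits, and each final site descends from one of them.

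If there were a non-terminal split, we could choose one with no split among its ancestors. A pair is created there, and both of its marks can be steered to terminal splits. This marking has at most two pairs, a contradiction. So there are exactly three splits, and (b) shows that the cubic part of $F$ is non-singular.

\emph{Corank $2$ and five splits.} Let $C_1$ be a single site, and define the trees $C_m:=(C_{m-1},C_1)$ and $D:=(C_2,C_2)$. Up to interchanging children, there are six binary trees with six leaves:
\[(C_5,C_1),\quad(C_4,C_2),\quad(C_3,C_3),\quad(C_2,D),\quad(C_1,(C_1,D)),\quad((C_3,C_2),C_1).\]
In the first five, let $f$ be a deepest leaf of the first entry. The root of the second entry then has label $1$. All splits in that entry are of kind (ii), except for the last split in $D$, which is of kind (iii). In the sixth tree, let $f$ be a deepest leaf of $C_3$. The only non-free split occurs at the root of $C_2$, which has label $2$. Thus $f$ is admissible, whatever the order of the splits.

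The Jacobian algebra of $F$ is $\mathcal{O}_\Gamma/(q_f)$, and it has embedding dimension $2$. By (d), the Jacobian ideal contains an element with non-degenerate quadratic part. Hence the cubic part $F_3$ is neither zero nor a cube. Degenerating $F$ to $F_3$, we get $\lct(F)\geq\lct(F_3)\geq 1/2$.

\emph{Corank $2$ and at most four splits.} By (b), after adding variables with terms $x^3+\frac{\eta}{2}x^2$ if necessary, $F$ is stably equivalent to a small deformation $G$ of $x_1^3+\dots+x_4^3$. As before, we are done unless $F_3$ is zero or a cube.

If $F_3$ is a non-zero cube, then $F$ is equivalent to $x^3+g_1(y)x+g_2(y)$. If $g_1$ has order at most $4$ or $g_2$ has order at most $6$, then $F$ is of type $E_6$, $E_7$, $E_8$ or $T_{2,3,m}$, and $\lct(F)\geq 1/2$. Otherwise, adding a small multiple of $y^7$ deforms $F$ to the singularity $E_{12}$. We normalize spectra to lie in $(0,4)$. In four variables, $E_{12}$ has the two spectral numbers $31/21$ and $34/21$ in the interval $(13/21,34/21]$. The spectrum of $x_1^3+\dots+x_4^3$ begins with $4/3$ and $5/3$, so it has only one element there. This contradicts Steenbrink's theorem \cite{Ste} that the number of spectral numbers in a half-open unit interval cannot increase under deformation.

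Finally, let $F_3=0$. After a unitary change of variables, the quadratic part of $G(x_1,x_2,v_1,v_2)$ is $h_1v_1^2+h_2v_2^2$ with $0<h_1\leq h_2\ll\eta$. The cubic part is $v_1Q_1(x)+v_2Q_2(x)+O(|v|^2)$. As it lies in a compact set of non-singular cubics, $(Q_1,Q_2)$ lies in a compact set of coprime pairs of binary quadratic forms. Eliminating $v$, we see that the quartic part $F_4$ is proportional to
\[Q_1^2+\vartheta(Q_2^2-4h_2R),\qquad\vartheta:=h_1/h_2\in(0,1],\]
with a quartic $R=O(\eta)$. We claim that it has no triple root when $\eta$ is small. Suppose that $\eta\to 0$ along a sequence. If $\vartheta$ has a positive limit, then the limit quartic is a product of two coprime quadratics. If $\vartheta\to 0$, then all roots approach those of $Q_1$. Near these we can write $Q_2^2-4h_2R=U^2$ with $U$ non-vanishing, and the factors $Q_1\pm i\sqrt{\vartheta}\,U$ have at most two zeros each and none in common. This proves the claim, and hence $\lct(F)\geq\lct(F_4)=1/2$.
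\end{proof}

From now on we fix $\nu^*$ as in Lemma~\ref{lem:history}, and as in Lemma~\ref{lem:six} if $n=6$.

\section{Bounds for the Jacquet--Whittaker function}

\subsection{Proof of Theorem~\ref{thm3}}
Let $n=6$. In \eqref{rep} we apply stationary phase in the $6-k$ non-degenerate variables. This leaves $h^{-k/2}$ times an integral in $k$ variables, whose phase is a small analytic deformation of $F$. We claim that this integral is $O(h^{(k-1)/2-\eps}\Nc(b))$. For $k\leq 1$ this is trivial. For $k=2$ it follows from Karpushkin's theorem \cite{Ka}: in two variables, the decay exponent of a real analytic phase, which is at least its log canonical threshold, remains valid uniformly under small analytic deformations, up to logarithms. For $k=3$, the singularity is parabolic of type $P_8$, and the uniform bound $O(h^{1-\eps})$ is due to Colin de Verdi\`ere \cite{CdV}; see also \cite[Ch.~6]{AGV2}. Therefore,
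\begin{equation}\label{omega}
\text{\eqref{Kpoint} holds with }\omega=1/2+\eps\text{ when }n=6.
\end{equation}
Since $(H-N)/2=10$, the upper bound in Theorem~\ref{thm3} follows from \eqref{Kdef}.

For the lower bound, we use the Jacobi matrix with spectrum $\nu$ that satisfies $p_j=p_{7-j}$ and $b_j=b_{6-j}>0$. It exists and depends continuously on $\nu$, see \cite{BG}. By symmetry, variations with $dp_j=-dp_{7-j}$ do not change the eigenvalues to first order. So the Hessian of $S$ at the corresponding critical point has a kernel of dimension at least $3$.

Consider a box about this point with sides $ch^{1/3}$ in three kernel directions and $ch^{1/2}$ in three complementary directions, where $c>0$ is small. On it, $S/h$ varies by $O(c)$, and $|a|\gg 1$ by Lemma~\ref{lem:local}. Inserting a smooth cutoff to this box in \eqref{rep} is an operation bounded on $L^\infty$, because it is conjugate, by a unimodular function, to convolution with a kernel of bounded $L^1$-norm. The operator $\Op_h(\chi)$ is bounded on $L^\infty$ as well. Evaluating at $q=0$, we get
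\[\sup_{|q|\leq 1}|K(b[q])|\gg h^{-3}\cdot h\cdot h^{3/2}\asymp T^{1/2}.\]
By \eqref{Kdef}, the proof of Theorem~\ref{thm3} is complete.

\subsection{The fourth moment}
Let $n$ be arbitrary, and put
\[\Mc(\nu):=\int_{\RR_{>0}^r}|K_{T,\nu}(b)|^4\,(b_1\cdots b_r)^2(1+|b|)^{n^3}\,d^\times b.\]

\begin{lemma}\label{lem:fourth}
There is a function $\mathcal{G}_T\geq 1$ on a fixed neighborhood of $\overline\Omega$ such that $\int\mathcal{G}_T\ll T^\eps$, and $\Mc(\nu)\ll\mathcal{G}_T(\tilde\nu)$ whenever $\nu\in\Omega$ and $|\tilde\nu-\nu|\leq 1/T$.
\end{lemma}

\begin{proof}
By \eqref{decay}, the range $|b|\geq C$ contributes $O(1)$. For each of the finitely many expressions \eqref{rep}, choose a fixed cutoff $\psi$ with small support that equals $1$ on the support of $a$, and put
\[I(q;b,\tilde\nu):=h^{-n/2}\int e^{i\Phi(\xi,q;b,\tilde\nu)/h}\psi(\xi)\,d\xi.\]
A smooth local average of $|I|^4$ over $(q,b,\tilde\nu)$ is $h^{-2n}$ times a single oscillatory integral. Here $b$ runs over a full real neighborhood of $b^0$, with Lebesgue measure. The phase restricts to $\Phi^{(4)}$ at $(b,\tilde\nu)=(b^0,\nu^*)$. By Lemma~\ref{lem:history}(a), (M2) and (M3), the average is $O(h^{-\eps})$. We define $\mathcal{G}_T(\tilde\nu)$ as $1$ plus the sum of the local integrals $\iint|I|^4\,dq\,db$.

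Replacing $\nu$ by $\tilde\nu$ in the phase of \eqref{rep} multiplies $a$ by a function with bounded derivatives. We expand the new amplitude by Fourier inversion. Up to a negligible error, \eqref{rep} is then
\[\ll\Nc(b)\int_{|v|\leq h^{-1/2}}(1+|v|)^{-A}\,|I(q+hv;b,\tilde\nu)|\,dv.\]
The bound for $\Mc(\nu)$ follows from Minkowski's inequality, because $\Nc(b)^4(b_1\cdots b_r)^2\,d^\times b\ll db$ by \eqref{Nbound}.
\end{proof}

\section{The pre-trace formula approach}

For an interval $I\subseteq\{1,\dots,r\}$, we put $y_I:=\prod_{j\in I}y_j$. There are $N$ non-empty intervals, and $\prod_Iy_I=\delta(y)$. We define
\[E(y):=T^r\prod_I\max(T,y_I).\]
Let $\mathcal{B}(y)$ be the set of points $x'y'$ with $|x'_{ij}|\leq 1/2$ and $y_j/4\leq y_j'\leq 4y_j$.

\begin{lemma}\label{lem:pretrace}
Every $\phi\in\Fc(T)$ satisfies $\phi(z)\ll T^{-A}$ on the part of the Siegel set where $\max y_j\geq T^{1+\eps}$. All but $O(T^{d-\eps/2})$ of the forms $\phi\in\Fc(T)$ satisfy $\Mc(\nu_\phi)\leq T^\eps$ and, on the rest of the Siegel set,
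\begin{equation}\label{good}
\int_{\mathcal{B}(y)}|\phi|^2\ll T^\eps\frac{E(y)}{T^d\delta(y)},\qquad|\phi(z)|^2\ll T^\eps\frac{E(y)^2}{T^d\delta(y)}.
\end{equation}
\end{lemma}

\begin{proof}
For $y_j\gg 1$ and $0<\varrho\ll 1$, we have
\begin{equation}\label{count}
\#\{\gamma\in\GL_n(\ZZ):\ \dist(z,\gamma z)\leq\varrho\}\ll\prod_I(1+\varrho y_I).
\end{equation}
Indeed, by the Siegel property these $\gamma$ lie in $O(1)$ cosets $\U_n(\ZZ)\gamma_0$. Two of them in the same coset differ by some $u\in\U_n(\ZZ)$ with $z^{-1}uz=1+O(\varrho)$, cf.\ \cite[Lemma~3]{BHM1}. We count such $u$ one superdiagonal at a time.

Averaging over a ball of radius $c/T$, with $c>0$ small, multiplies each $\phi\in\Fc(T)$ by a number of modulus at least $1/2$. By \eqref{count}, the automorphic kernel of this operator has squared $L^2$-norm $O(E(y))$ in the second variable. Bessel's inequality and the Cauchy--Schwarz inequality give
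\begin{equation}\label{bessel}
\sum_{\phi\in\Fc(T)}|\phi(z)|^2\ll E(y),\qquad|\phi(z)|^2\ll E(y)\int_{\mathcal{B}(y)}|\phi|^2.
\end{equation}
As $\mathcal{B}(y)$ has volume $\asymp\delta(y)^{-1}$, we obtain \eqref{good} by applying Markov's inequality on $O((\log T)^r)$ dyadic boxes.

Using a smooth kernel instead, we see that the right derivatives of $\phi$ of order $A$ are $O(T^AE(y)^{1/2})$. Consider the abelian unipotent radical of the maximal parabolic subgroup corresponding to $y_j$. Conjugation by $z^{-1}$ contracts it by a factor $O(1/y_j)$, and $\phi$ has mean zero along it. Fourier expansion and integration by parts give $\phi(z)\ll(T/y_j)^AE(y)^{1/2}$ for large $A$. This proves the first claim.

Finally, the test function of \cite[Section~2]{BM} for a spectral ball of radius $O(1)$ has bounded support and size $O(T^N)$. By the pre-trace inequality and \eqref{count}, the sum of $|\phi(z)|^2$ over such a ball is $O(T^N\delta(y))$. Integrating over $y_j\leq T^{1+\eps}$, we find that the ball contains $O(T^N(\log T)^r)$ forms. Lemma~\ref{lem:fourth} now gives
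\[\sum_{\phi\in\Fc(T)}\Mc(\nu_\phi)\ll T^r\sum_{\phi\in\Fc(T)}\int_{|\tilde\nu-\nu_\phi|\leq 1/T}\mathcal{G}_T(\tilde\nu)\,d\tilde\nu\ll T^{d+\eps/2},\]
and we apply Markov's inequality once more.
\end{proof}

We call $\phi$ \emph{typical} if it is not among the exceptions in Lemma~\ref{lem:pretrace}. We call a point of the Siegel set with $\max y_j\leq T^{1+\eps}$ \emph{high} if
\begin{equation}\label{high}
y_jy_{j+1}\geq T^{1+2\eps}\qquad\text{for all}\qquad 1\leq j\leq n-3,
\end{equation}
or if the same inequality holds for all $2\leq j\leq n-2$. Otherwise we call it \emph{low}.

\begin{lemma}\label{lem:low}
Let $\phi$ be typical. If $n=6$, then $\phi(z)\ll T^{10+O(\eps)}$ at low points. If $n\geq 9$, then the integral of $|\phi|^4$ over the low points is $O(T^{H-2N+O(\eps)})$.
\end{lemma}

\begin{proof}
At a low point we have $y_j=T^{t_j+O(\eps)}$, where $t$ lies in a polytope
\[\{t\in[0,1]^r:\ t_i+t_{i+1}\leq 1,\ t_l+t_{l+1}\leq 1\}\qquad\text{with}\qquad i\leq n-3,\quad l\geq 2.\]
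Put $t_I:=\sum_{j\in I}t_j$. Up to $O(\eps)$, the bounds \eqref{good} give the exponents
\[g(t):=r+\sum_I|t_I-1|\qquad\text{and}\qquad g'(t):=g(t)-N+\sum_I\max(0,1-t_I)\]
for $|\phi(z)|^2$ and for the integral of $|\phi|^4$ over a dyadic box, respectively. Both functions are convex, so it suffices to consider the vertices of the polytope. These have entries in $\{0,1\}$, and their set $J$ of zero entries is different from $\emptyset$, $\{1\}$ and $\{r\}$. At such a vertex,
\[g=r+H-N-\Sigma_2,\qquad g'=r+H-2N-\Sigma_3,\qquad\text{where}\qquad\Sigma_a:=\sum_{j\in J}j(n-j)-a\,\#\{I:\ I\subseteq J\}.\]
A maximal interval of length $m$ in $J$ contributes to $\Sigma_a$ at least
\[\sigma_a(m):=\frac{m(m+1)}{2}\left(n-a-\frac{2m+1}{3}\right),\]
and an isolated element other than $1$ and $r$ contributes at least $2n-4-a$.

For $n=6$, the values of $\sigma_2$ are $3,7,10,10,5$. Hence $\Sigma_2\geq 5$ and $g\leq 20$. For $n\geq 9$, each of the numbers
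\[2\sigma_3(1)=2n-8,\qquad 2n-7,\qquad\sigma_3(2)=3n-14,\qquad\sigma_3(r)=n(n-1)(n-8)/6\]
is at least $r$. Since $\sigma_3$ is log-concave on $[1,r]$, we get $\Sigma_3\geq r$ and $g'\leq H-2N$.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and \ref{thm2}}

\subsection{The lower bounds}
The first Whittaker coefficient of $\phi$ is $\rho_\phi\Wc_\mu(y)$ with a constant $\rho_\phi$. By Rankin--Selberg theory and \cite[Thm.~2]{Li}, we have $|\rho_\phi|^2\asymp L(1,\phi,\Ad)^{-1}\gg T^{-\eps}$. This coefficient is an integral of $\phi$ over $\U_n(\ZZ)\bs\U_n(\RR)$, so for $n=6$, Theorem~\ref{thm3} gives
\begin{equation}\label{lower1}
\|\phi\|_\infty\gg T^{21/2-\eps}.
\end{equation}
The Siegel set covers $X_n$ with bounded multiplicity. Hence \eqref{Kdef}, \eqref{mass} and H\"older's inequality give, for every $n$,
\begin{equation}\label{lower2}
\|\phi\|_4^4\gg|\rho_\phi|^4\,T^{H-2N}\int_{\mathcal{D}}|K(b)|^4\,d^\times b\gg T^{H-2N-\eps}.
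\end{equation}
In the same way, the integral of $|\phi|^2$ over $b(y)\in\mathcal{D}$ is $\gg|\rho_\phi|^2T^{-N}$. Comparing with \eqref{good}, we see that typical forms satisfy $|\rho_\phi|^2\ll T^\eps$.

\subsection{The Fourier--Whittaker expansion}
Let $\phi$ be typical. It remains to estimate $\phi$ at high points. Passing to the dual form reverses the order of the $y_j$, and it preserves $|\rho_\phi|$ and $|\Wc_\mu|$. We can therefore assume \eqref{high}.

By \cite[Thm.~9.3.11]{Go} and \eqref{Kdef}, we have
\begin{equation}\label{fw}
\phi(z)\ll T^\eps\sum_{\gamma\in\U_{n-1}(\ZZ)\bs\SL_{n-1}(\ZZ)}V(\gamma z),\qquad V(z):=T^{-N/2}\delta(y)^{1/2}\sum_{m\in\ZZ_{\geq 1}^r}|\lambda_\phi(m)|\,|K(b(my))|.
\end{equation}
Here $my$ has the coordinates $m_jy_j$. By \cite{LRS} and Shintani's formula, there is $\vartheta_n<1/2$ such that
\begin{equation}\label{hecke}
\lambda_\phi(m)\ll\prod_{j=1}^r m_j^{\vartheta_n\min(j,n-j)}.
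\end{equation}
Together with \eqref{Kpoint}, this gives
\begin{equation}\label{Vbound}
V(z)\ll T^{(H-N)/2+\omega}\prod_{j=1}^r\Bigl(\frac{y_j}{T}\Bigr)^{e_j}\Bigl(1+\frac{y_j}{T}\Bigr)^{-A},\qquad e_j:=\frac{j(n-j)-\min(j,n-j)}{2}-1\geq 1.
\end{equation}

We now restrict the sum over $\gamma$ by the geometry of numbers, in the spirit of \cite{BHM2}. The lattice spanned by the rows of $z$ has minimum $\gg 1$. If all $y_j(\gamma z)$ are at most $R\geq 1$, then the rows of $\gamma z$ have length $O(R^n)$ after reduction by $\U_n(\ZZ)$. So there are $O(R^{O(1)})$ such $\gamma$, and by \eqref{Vbound} we can discard the terms with $\max y_j(\gamma z)>T^{1+\eps}$.

Let $\gamma$ be one of the remaining elements, and let $\mathcal{E}_j$ be the span of the last $j$ rows of $z$. We claim that the last $j$ rows of $\gamma z$ also span $\mathcal{E}_j$ for all $j\leq n-2$. This is clear for $j=1$. If it holds up to some $j\leq n-3$, then the next row of $\gamma z$ has distance at most $T^{1+\eps}y_1\cdots y_{j-1}$ from $\mathcal{E}_j$. On the other hand, a lattice vector outside $\mathcal{E}_{j+1}$ has distance $\gg y_1\cdots y_{j+1}$ from $\mathcal{E}_j$. By \eqref{high}, the row lies in $\mathcal{E}_{j+1}$, which proves the claim.

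Thus, up to signs and $\U_{n-1}(\ZZ)$, the matrix $\gamma$ lies in the upper-left copy of $\SL_2(\ZZ)$. Let $(k,l)$ be the bottom row of this block, and put $\zeta:=x_{12}+iy_{n-1}$. Then $\gamma$ multiplies $y_{n-2}$ by $|k\zeta+l|$, divides $y_{n-1}$ by $|k\zeta+l|^2$, and fixes the other $y_j$. In particular, it preserves
\[Y:=\frac{T^3}{y_{n-2}^2y_{n-1}},\qquad T^{-3\eps}\leq Y\ll T^3.\]
The number of coprime pairs with $|k\zeta+l|\leq T^{1+\eps}/y_{n-2}$ is
\begin{equation}\label{pairs}
\ll 1+T^{2\eps-1}Y\ll T^{O(\eps)}Y^{2/3}.
\end{equation}

\subsection{Conclusion}
Let $n=6$. Then $(e_j)=(1,2,2,2,1)$, so \eqref{omega} and \eqref{Vbound} show that each remaining term in \eqref{fw} is $O(T^{21/2+\eps}Y^{-1})$. By \eqref{pairs}, we get $\phi(z)\ll T^{21/2+O(\eps)}$ at high points. Together with Lemmas~\ref{lem:pretrace}--\ref{lem:low} and \eqref{lower1}, this proves Theorem~\ref{thm1}.

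Let $n\geq 9$. By H\"older's inequality and \eqref{pairs}, we have
\[|\phi(z)|^4\ll T^{-A}+T^{O(\eps)}\sum_\gamma Y(\gamma z)^2V(\gamma z)^4\]
at points satisfying \eqref{high}. After unfolding, the integral of the last sum is $\ll\int Y^2V^4\delta^{-1}\,d^\times y$. Put
\[a_j:=j(n-j)\quad(j\leq n-3),\qquad a_{n-2}:=2n-8,\qquad a_{n-1}:=n-3,\]
so that $Y^2\delta(y)=T^H\prod(y_j/T)^{a_j}$. All $a_j$ are at least $4$. Minkowski's inequality and the substitution $b=b(my)$ therefore give
\[\left(\int Y^2V^4\delta^{-1}\,d^\times y\right)^{1/4}\ll T^{(H-2N)/4}\Mc(\nu_\phi)^{1/4}\sum_m|\lambda_\phi(m)|\prod_{j=1}^r m_j^{-a_j/4}.\]
For $n\geq 9$ we have $a_j/4\geq 1+\min(j,n-j)/2$, so the sum over $m$ is $O(1)$ by \eqref{hecke}. As $\phi$ is typical, the high points contribute $O(T^{H-2N+O(\eps)})$ to $\|\phi\|_4^4$. Lemmas~\ref{lem:pretrace}--\ref{lem:low} give the same bound for the rest of $X_n$, and \eqref{lower2} is the matching lower bound. Since $H-2N=n(n-1)(n-5)/6$ and $\lambda_\phi\asymp T^2$, this proves Theorem~\ref{thm2}.

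\begin{thebibliography}{BHM2}

\bibitem[AGV1]{AGV1} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, \emph{Singularities of differentiable maps, Vol.~I}, Birkh\"auser, 1985.

\bibitem[AGV2]{AGV2} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, \emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.

\bibitem[BHM1]{BHM1} V. Blomer, G. Harcos, P. Maga, \emph{On the global sup-norm of $\GL(3)$ cusp forms}, Israel J. Math. \textbf{229} (2019), 357--379.

\bibitem[BHM2]{BHM2} V. Blomer, G. Harcos, P. Maga, \emph{Analytic properties of spherical cusp forms on $\GL(n)$}, J. Anal. Math. \textbf{140} (2020), 483--510.

\bibitem[BM]{BM} V. Blomer, P. Maga, \emph{Subconvexity for sup-norms of cusp forms on $\mathrm{PGL}(n)$}, Selecta Math. \textbf{22} (2016), 1269--1287.

\bibitem[BG]{BG} C. de Boor, G. H. Golub, \emph{The numerically stable reconstruction of a Jacobi matrix from spectral data}, Linear Algebra Appl. \textbf{21} (1978), 245--260.

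\bibitem[BT]{BT} F. Brumley, N. Templier, \emph{Large values of cusp forms on $\GL_n$}, Selecta Math. \textbf{26} (2020), Paper No.~63.

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Nombre de points entiers dans une famille homoth\'etique de domaines de $\RR^n$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 559--575.

\bibitem[FT]{FT} G. Felber, D. T\'oth, \emph{Bounds on Whittaker functions for $\GL(n)$}, arXiv:2609.06501.

\bibitem[Gi]{Gi} A. Givental, \emph{Stationary phase integrals, quantum Toda lattices, flag manifolds and the mirror conjecture}, Amer. Math. Soc. Transl. Ser.~2 \textbf{180} (1997), 103--115.

\bibitem[Go]{Go} D. Goldfeld, \emph{Automorphic forms and $L$-functions for the group $\GL(n,\RR)$}, Cambridge University Press, 2006.

\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995), 301--320.

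\bibitem[Ka]{Ka} V. N. Karpushkin, \emph{A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables}, J. Soviet Math. \textbf{35} (1986), 2809--2826.

\bibitem[Ko]{Ko} B. Kostant, \emph{Quantization and representation theory}, London Math. Soc. Lecture Note Ser. \textbf{34} (1979), 287--316.

\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), 727--755.

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. \textbf{66}, Part~2 (1999), 301--310.

\bibitem[MT]{MT} J. Matz, N. Templier, \emph{Sato--Tate equidistribution for families of Hecke--Maass forms on $\SL(n,\RR)/\mathrm{SO}(n)$}, Algebra Number Theory \textbf{15} (2021), 1343--1428.

\bibitem[MSS]{MSS} L. Maxim, M. Saito, J. Sch\"urmann, \emph{Thom--Sebastiani theorems for filtered $\mathcal{D}$-modules and for multiplier ideals}, Int. Math. Res. Not. (2020), 91--111.

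\bibitem[Mo]{Mo} J. Moser, \emph{Finitely many mass points on the line under the influence of an exponential potential -- an integrable system}, Lecture Notes in Phys. \textbf{38} (1975), 467--497.

\bibitem[MP]{MP} M. Musta\c{t}\u{a}, M. Popa, \emph{Hodge ideals for $\mathbb{Q}$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020), e19.

\bibitem[Sai]{Sai} M. Saito, \emph{On microlocal $b$-function}, Bull. Soc. Math. France \textbf{122} (1994), 163--184.

\bibitem[Sar]{Sar} P. Sarnak, \emph{Letter to Morawetz}, 2004.

\bibitem[SY]{SY} C. Schnell, R. Yang, \emph{Higher multiplier ideals}, arXiv:2309.16763.

\bibitem[Sta]{Sta} E. Stade, \emph{Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals}, Israel J. Math. \textbf{127} (2002), 201--219.

\bibitem[Ste]{Ste} J. H. M. Steenbrink, \emph{Semicontinuity of the singularity spectrum}, Invent. Math. \textbf{79} (1985), 557--565.

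\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
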